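\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\prm}{\mathbf 1_{\mathcal P}}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The ratios of consecutive prime gaps are everywhere dense}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11N05, 11N36}

\begin{abstract}
Let $d_m$ be the $m$th gap between primes. We show that every positive real number is a limit point of $d_{m+1}/d_m$, and indeed that this ratio falls in any given interval of positive reals for a positive proportion of $m$. We also show that two consecutive gaps can be prescribed at will, up to a bounded error.

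The proof has two parts. One is a form of the Maynard--Tao sieve which makes each of many short windows fairly likely to hold exactly one prime, but says nothing about which windows do so together. The other is an increment argument, which forces some such prime to have its two neighbours in prescribed places.
\end{abstract}

\maketitle

\section{Introduction}

Write $p_m$ for the $m$th prime and $d_m:=p_{m+1}-p_m$. It is an old conjecture, going back to Erd\H{o}s, that the ratios $d_{m+1}/d_m$ are dense in $(0,\infty)$. The usual probabilistic model suggests a good deal more. In that model successive gaps behave like independent exponential random variables (Gallagher \cite{gallagher} derived the Poisson law for the primes from the Hardy--Littlewood conjectures), and so the ratio should have a limiting distribution with density $(1+t)^{-2}$.

The comparison of consecutive gaps began in 1948. Erd\H{o}s and Tur\'an \cite{erdos-turan} proved that $d_{m+1}-d_m$ changes sign infinitely often, and Erd\H{o}s \cite{erdos48} that
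\[ \liminf_{m\to\infty} \frac{d_{m+1}}{d_m}<1<\limsup_{m\to\infty}\frac{d_{m+1}}{d_m}. \]
He conjectured \cite{erdos55} that these two limits are $0$ and $\infty$. This was confirmed by Pintz \cite{pintz}, using Zhang's work \cite{zhang} on bounded gaps. The sieve of Maynard \cite{maynard} and Tao then allowed Banks, Freiberg and Turnage-Butterbaugh \cite{bftb} to find arbitrarily long increasing and decreasing runs of gaps. As for the values between $0$ and $\infty$, Hildebrand and Maier \cite{hildebrand-maier} showed that the limit points of $(d_m,d_{m+1})/\log p_m$ form a set of positive measure, so the same is true for the ratios. To our knowledge, however, no particular number in $(0,\infty)$, not even $1$, has been shown to be a limit point of $d_{m+1}/d_m$.

We prove the conjecture.

\begin{theorem}\label{dense}
Every point of $[0,\infty]$ is a limit point of the sequence $d_{m+1}/d_m$.
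\end{theorem}

The argument finds as many $m$ as one could hope for, up to a constant factor.

\begin{theorem}[Every interval receives a positive proportion]\label{proportion}
Let $0<\alpha<\beta<\infty$. Then
\[ \liminf_{M\to\infty}\frac1M\,\#\Big\{m\leq M:\ \alpha<\frac{d_{m+1}}{d_m}<\beta\Big\}>0. \]
\end{theorem}

We can also control the two gaps separately, both when they are bounded and when they are of average order.

\begin{theorem}[Prescribing two consecutive gaps]\label{bounded}
There is an absolute constant $C$ such that, for any $D,D'\geq0$, there are infinitely many $m$ with
\[ |d_m-D|\leq C\qquad\text{and}\qquad|d_{m+1}-D'|\leq C. \]
\end{theorem}

\begin{theorem}[A square of limit points]\label{square}
There is an absolute constant $c>0$ such that every point of $[0,c]^2$ is a limit point of $(d_m,d_{m+1})/\log p_m$. Moreover this pair lies in any given neighbourhood of such a point for a set of $m$ of positive upper density.
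\end{theorem}

For a single gap, the analogues of Theorem \ref{bounded} and of the first assertion of Theorem \ref{square} are due to Pintz \cite{pintz}. More is known about the limit points of $d_m/\log p_m$ through the work of Banks, Freiberg and Maynard \cite{bfm} and of Merikoski \cite{merikoski}.

\section{An outline of the proof}

Fix some disjoint windows. The Maynard--Tao sieve gives a way of choosing a random integer $n$ so that each window, once translated by $n$, holds exactly one prime with probability at least $\eta$, while the spaces between the windows hold none. What matters for us is that $\eta$ is an absolute constant. It does not depend on how many windows there are, or on how short they are. Splitting a tuple into blocks, and using an upper bound for prime pairs to get a single prime in a block, is an idea of Banks, Freiberg and Maynard \cite{bfm}. To obtain a positive proportion we average over tuples and bound the second moment of the resulting weight, as Goldston, Pintz and Y{\i}ld{\i}r{\i}m \cite{gpy} did for small gaps.

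We would like to take three windows, spaced in the desired ratio, and find a prime in each. The sieve does not provide this, since three events of probability $\eta$ may well be disjoint. But only the \emph{middle} prime has to be alone in its window. On either side we may use a whole configuration $\Gamma$ of windows, provided it is narrow, and we need only know that it contains at least one prime.

So place a window between two copies of $\Gamma$. Suppose that when the middle window holds exactly one prime, one of the two copies is usually empty. Then the new configuration is appreciably more likely to contain a prime than a copy of $\Gamma$ is. We now take the new configuration as $\Gamma$ and repeat. A probability cannot keep increasing by a fixed amount, so at some stage the middle prime often has a neighbour on each side. This proves Theorem \ref{proportion}. For Theorems \ref{bounded} and \ref{square} we instead choose $\Gamma$ at the outset so that no appreciable increase is possible. The two copies may then be put in any positions we please.

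The sieve statement is formulated in \S\ref{sec-profiles}, and the theorems are deduced from it in \S\S\ref{sec-tree}--\ref{sec-extremal}. It is proved in \S\S\ref{sec-sieve}--\ref{sec-corr} and the Appendix. The only substantial results that we assume are the prime number theorem and the Bombieri--Vinogradov theorem.

\section{Configurations and profiles}\label{sec-profiles}

Throughout, $x$ is a large real number, $L:=\log x$, and $o(1)$ refers to the limit $x\to\infty$. Implied constants may depend on any object described as fixed. We put
\[ \eta:=\frac1{500},\qquad J:=\frac4\eta=2000. \]

\begin{definition}[Configurations]
A \emph{configuration} $\Gamma$ is a finite non-empty collection of pairwise disjoint subsets of $\R$, called \emph{cells}, of one of two kinds. In a \emph{continuous} configuration the cells are compact intervals of positive length. In a \emph{discrete} configuration \emph{of type $(K,Q)$} they are $K$-element subsets of $Q\Z$. The \emph{span} $I(\Gamma)$ is the smallest interval containing every cell. The \emph{scale} is $\ell:=L$ in the continuous case and $\ell:=1$ in the discrete case.
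\end{definition}

\begin{definition}[Profiles]
A \emph{profile} on $\Gamma$ is a function $N:\Gamma\to\{0,1,2,\dots\}$. An integer $n\in(x,2x]$ \emph{has profile $N$} if $n+\ell B$ contains exactly $N(B)$ primes for each $B\in\Gamma$, and $n+\ell I(\Gamma)$ contains no other primes.

A profile $N$ on a continuous configuration is \emph{frequent} if
\[ \limsup_{x\to\infty}\frac1x\,\#\{n\in(x,2x]: n\text{ has profile }N\}>0. \]
A profile on a discrete configuration is \emph{frequent} if infinitely many $n$ have it.
\end{definition}

Note that $n$ has no profile at all if a prime falls between the cells.

\begin{lemma}\label{heredity}
Let $N$ be a frequent profile on $\Gamma$.
\begin{itemize}
\item[(i)] The corresponding profile on $\Gamma+t$ is frequent, for any $t\in\R$ in the continuous case and any $t\in Q\Z$ in the discrete case.
\item[(ii)] If $\Gamma'\subseteq\Gamma$ and $I(\Gamma')$ meets no cell of $\Gamma\setminus\Gamma'$, then the restriction of $N$ to $\Gamma'$ is frequent.
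\end{itemize}
\end{lemma}

\begin{proof}
In (ii), any $n$ with profile $N$ has the restricted profile on $\Gamma'$. In the discrete case of (i), replace $n$ by $n-t$. In the continuous case replace $n$ by $n-\lfloor tL\rfloor$. This works unless the new integer leaves $(x,2x]$, or there is a prime within distance $1$ of $n+Le$ for some endpoint $e$ of a cell. Only $O(x/L)$ values of $n$ are excluded in this way.
\end{proof}

Everything we need to know about the primes is contained in the next proposition.

\begin{proposition}[Isolating primes]\label{isolate}
For each $R\geq1$ there are positive integers $K$ and $Q$ with the following property. Let $\Gamma$ be a fixed configuration with at most $R$ cells. Assume either that $\Gamma$ is continuous and $I(\Gamma)\subseteq[0,\eta]$, or that $\Gamma$ is discrete of type $(K,Q)$ and $I(\Gamma)\subseteq[0,\infty)$. Then for all large $x$ there is a probability measure $\Prob_x$ on the integers in $(x,2x]$ such that
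\begin{itemize}
\item[(a)] every $n$ in the support of $\Prob_x$ has a profile $N_n$, with values at most $K$;
\item[(b)] $\Prob_x(N_n(B)=1)\geq\eta$ for every $B\in\Gamma$;
\item[(c)] in the continuous case, $\Prob_x(E)\ll(|E|/x)^{1/2}$ uniformly for all sets $E$ of integers in $(x,2x]$.
\end{itemize}
\end{proposition}

We shall combine this with a simple pointwise inequality. Suppose that
\begin{equation}\label{triple}
\Gamma^*=\Gamma_-\cup\{B\}\cup\Gamma_+,\qquad \max I(\Gamma_-)<\min B,\quad \max B<\min I(\Gamma_+).
\end{equation}
Given a profile $N$, call a collection of cells \emph{occupied} if $N$ is not identically zero on it. Say that $B$ is \emph{flanked} (in $\Gamma^*$) if $N(B)=1$ and both $\Gamma_-$ and $\Gamma_+$ are occupied.

\begin{lemma}[Flanking]\label{flank}
Let $\Gamma^*$ be as in \eqref{triple}.
\begin{itemize}
\item[(i)] If $n$ has a profile in which $B$ is flanked, then there are three consecutive primes lying in $n+\ell I(\Gamma_-)$, $n+\ell B$ and $n+\ell I(\Gamma_+)$ respectively.
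\item[(ii)] For every profile $N$ on $\Gamma^*$ we have
\[ 2\cdot\one_{\Gamma^*\text{ occupied}}\geq\one_{\Gamma_-\text{ occupied}}+\one_{\Gamma_+\text{ occupied}}+\one_{N(B)=1}-\one_{B\text{ flanked}}. \]
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take the last prime in $n+\ell I(\Gamma_-)$, the unique prime in $n+\ell B$, and the first prime in $n+\ell I(\Gamma_+)$. For (ii), note that both sides vanish if $\Gamma^*$ is unoccupied. The right-hand side never exceeds $2$, because $B$ is flanked whenever the first three terms all equal $1$.
\end{proof}

\section{A binary tree of windows, and the proof of Theorem \ref{proportion}}\label{sec-tree}

\begin{proof}[Proof of Theorem \ref{proportion} assuming Proposition \ref{isolate}]
Choose $\theta\in(0,1)$ with $\alpha<(1-\theta)/\theta<\beta$. Then choose $\eps>0$ so small that the intervals $[0,\eps]$, $[\theta,\theta+\eps]$ and $[1-\eps,1]$ are disjoint and in this order, and that
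\begin{equation}\label{shape}
\alpha<\frac{w-v}{v-u}<\beta\qquad\text{for all }u\in[0,\eps],\ v\in[\theta,\theta+\eps],\ w\in[1-\eps,1].
\end{equation}
Define continuous configurations, each with span $[0,1]$, by
\[ \Gamma_0:=\{[0,1]\},\qquad \Gamma_j:=\eps\Gamma_{j-1}\cup\{[\theta,\theta+\eps]\}\cup(1-\eps+\eps\Gamma_{j-1}). \]
Apply Proposition \ref{isolate} to $\Gamma:=\eta\Gamma_J$. For $0\leq j\leq J$, the construction exhibits $2^{J-j}$ scaled translates of $\Gamma_j$ inside $\Gamma$, which we call the copies of $\Gamma_j$. The span of a copy meets no cell outside that copy. For $j\geq1$ each copy of $\Gamma_j$ has the form \eqref{triple}, and each copy of $\Gamma_{j-1}$ occurs as $\Gamma_-$ or $\Gamma_+$ in exactly one copy of $\Gamma_j$.

Let $E$ be the set of $n\in(x,2x]$ for which $[n,n+L]$ contains primes $p_m,p_{m+1},p_{m+2}$ with $\alpha<d_{m+1}/d_m<\beta$. By Lemma \ref{flank}(i) and \eqref{shape}, we have $n\in E$ whenever the middle cell of some copy is flanked in that copy under the profile $N_n$.

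Let $y_j$ be the $\Prob_x$-probability that a copy of $\Gamma_j$ is occupied, averaged over the $2^{J-j}$ copies. Take expectations in Lemma \ref{flank}(ii), use property (b), and average over the copies of $\Gamma_j$. This gives
\[ 2y_j\geq2y_{j-1}+\eta-\Prob_x(E)\qquad(1\leq j\leq J). \]
On summing over $j$ we obtain $2\geq J(\eta-\Prob_x(E))$, that is, $\Prob_x(E)\geq\eta/2$. Property (c) now shows that $|E|\gg x$ for all large $x$.

A given index $m$ accounts for at most $L+1$ elements of $E$. Hence there are $\gg x/L$ indices $m$ with $p_m\leq3x$ and $\alpha<d_{m+1}/d_m<\beta$. Taking $x=p_M/3$, so that $x/L\gg M$, we obtain the theorem.
\end{proof}

Theorem \ref{dense} follows immediately.

\section{Extremal configurations, and the proofs of Theorems \ref{bounded} and \ref{square}}\label{sec-extremal}

The argument just given does not say at which level of the tree the three primes are found, and so it controls only the ratio of the gaps. To control their sizes we pass to the limit in $x$, and compare all configurations at once.

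\begin{definition}
A random profile $N$ on $\Gamma$ is \emph{isolating} if it takes finitely many values, all of them frequent, and $\Prob(N(B)=1)\geq\eta$ for every $B\in\Gamma$. If $\Gamma$ has an isolating random profile, we set
\[ u(\Gamma):=\inf\Prob(\Gamma\text{ is occupied}), \]
the infimum being over all isolating random profiles on $\Gamma$.
\end{definition}

By Lemma \ref{heredity}(i), both the existence and the value of $u(\Gamma)$ are unaffected by the translations allowed there.

\begin{lemma}\label{exists}
The quantity $u(\Gamma)$ is defined for every continuous configuration whose span has length at most $\eta$. If $R,K,Q$ are as in Proposition \ref{isolate}, it is also defined for every discrete configuration of type $(K,Q)$ with at most $R$ cells.
\end{lemma}

\begin{proof}
Translate $\Gamma$ so that its span starts at $0$, and apply Proposition \ref{isolate}. By (a), the profiles $N_n$ lie in a finite set independent of $x$. Thus their law under $\Prob_x$ converges along some sequence $x\to\infty$, and the limit inherits (b). A profile with positive limiting probability is frequent: this is immediate in the discrete case, and follows from (c) in the continuous case.
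\end{proof}

\begin{lemma}[No increment implies flanking]\label{increment}
Let $\Gamma^*$ be as in \eqref{triple}, where $\Gamma_-$ and $\Gamma_+$ are translates of one configuration $\Gamma$. Suppose that $u(\Gamma)$ and $u(\Gamma^*)$ are defined and that
\[ u(\Gamma^*)<u(\Gamma)+\eta/2. \]
Then $\Gamma^*$ has a frequent profile in which $B$ is flanked.
\end{lemma}

\begin{proof}
Take an isolating random profile on $\Gamma^*$ under which $\Gamma^*$ is occupied with probability less than $u(\Gamma)+\eta/2$. By Lemma \ref{heredity}(ii) its restrictions to $\Gamma_-$ and $\Gamma_+$ are isolating. Each of $\Gamma_-$ and $\Gamma_+$ is therefore occupied with probability at least $u(\Gamma)$. Lemma \ref{flank}(ii) gives
\[ \Prob(B\text{ is flanked})\geq2u(\Gamma)+\eta-2\,\Prob(\Gamma^*\text{ is occupied})>0. \]
Every value of the random profile is frequent, so we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded} assuming Proposition \ref{isolate}]
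Let $K$ and $Q$ correspond to $R=3^J$. All configurations in this proof are discrete of type $(K,Q)$. For $0\leq j\leq J$ let $u_j$ be the supremum of $u(\Gamma)$ over configurations with at most $3^j$ cells. As $0\leq u_0\leq\dots\leq u_J\leq1$, there is some $j<J$ with
\[ u_{j+1}\leq u_j+1/J=u_j+\eta/4. \]
Fix a configuration $\Gamma$ with at most $3^j$ cells and $u(\Gamma)>u_j-\eta/4$. After a translation we may assume that $I(\Gamma)=[0,w]$. Let $B$ be any cell of $\Gamma$.

Now let $a,b>w$ be arbitrary multiples of $Q$, and consider
\begin{equation}\label{star}
\Gamma^*:=(\Gamma-a)\cup\{B\}\cup(\Gamma+b).
\end{equation}
This has the form \eqref{triple}, and it has at most $2\cdot3^j+1\leq3^{j+1}$ cells. Hence $u(\Gamma^*)\leq u_{j+1}<u(\Gamma)+\eta/2$. By Lemmas \ref{increment} and \ref{flank}(i), for infinitely many $n$ there are consecutive primes
\[ p_m\in n-a+[0,w],\qquad p_{m+1}\in n+[0,w],\qquad p_{m+2}\in n+b+[0,w]. \]
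These satisfy $|d_m-a|\leq w$ and $|d_{m+1}-b|\leq w$. Every $D\geq0$ is within $w+Q$ of a multiple of $Q$ exceeding $w$, so the theorem holds with $C:=2w+Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{square} assuming Proposition \ref{isolate}]
For $0<\rho\leq\eta$ let $U(\rho)$ be the supremum of $u(\Gamma)$ over continuous configurations whose span has length at most $\rho$. Put $U_0:=\inf_\rho U(\rho)$, fix $\rho$ with $U(\rho)\leq U_0+\eta/4$, and set $c:=\rho/3$.

Let $a,b\in(0,c]$ and $0<w<\min(a,b)$. Since $U(w)\geq U_0$, there is a continuous configuration $\Gamma$ with $I(\Gamma)\subseteq[0,w]$ and $u(\Gamma)>U_0-\eta/4$. Put $B:=[0,w]$ and define $\Gamma^*$ by \eqref{star}. Its span has length at most $a+b+w\leq\rho$, and so $u(\Gamma^*)\leq U(\rho)<u(\Gamma)+\eta/2$.

By Lemmas \ref{increment} and \ref{flank}(i), there are arbitrarily large $x$ such that, for $\gg x$ integers $n\in(x,2x]$, the interval $[n-L,n+L]$ contains primes $p_m,p_{m+1},p_{m+2}$ with
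\[ |d_m-aL|\leq wL,\qquad|d_{m+1}-bL|\leq wL. \]
This gives $\gg x/L$ distinct indices $m$, all of size $O(x/L)$ and with $\log p_m=L+O(1)$. Thus each coordinate of $(d_m,d_{m+1})/\log p_m$ is within $2w$ of the corresponding coordinate of $(a,b)$ for a set of $m$ of positive upper density. Since $w$ may be taken arbitrarily small, and $(0,c]^2$ is dense in $[0,c]^2$, the theorem follows.
\end{proof}

\section{A sieve weight which isolates primes}\label{sec-sieve}

It remains to prove Proposition \ref{isolate}. In this section we do so assuming two estimates of a standard type, whose proofs are deferred to \S\ref{sec-corr} and the Appendix.

Write $\E\,\Phi(n):=x^{-1}\sum_{x<n\leq2x}\Phi(n)$, and let $\prm$ be the indicator function of the primes. A \emph{test function} is the restriction to $[0,\infty)$ of a real-valued smooth function of compact support on $\R$. For a test function $F$, let $s(F)$ be the least $s\geq0$ such that $F$ vanishes on $[s,\infty)$, and define
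\[ \lambda_F(n):=\sum_{e\mid n}\mu(e)F\Big(\frac{\log e}{L}\Big). \]
Observe that
\begin{equation}\label{at-primes}
\lambda_F(p)=F(0)\qquad\text{if $p>x$ is prime and $s(F)\leq1$.}
\end{equation}
By a \emph{factor} we mean either a product $\lambda_{F_1}\cdots\lambda_{F_a}$ with $a\geq1$, which has \emph{level} $s(F_1)+\dots+s(F_a)$, or the function $\prm$, which has level $0$.

For a tuple $h=(h_1,\dots,h_k)$ of integers let $r_p(h)$ be the number of residue classes modulo $p$ that it meets. When the $h_i$ are distinct, the singular series is
\[ \Sing(h):=\prod_p\sigma_p(h),\qquad\sigma_p(h):=\Big(1-\frac{r_p(h)}p\Big)\Big(1-\frac1p\Big)^{-k}. \]
It depends only on the set of entries of $h$. It is positive if $r_p(h)<p$ for all $p$.

\begin{proposition}[Correlation estimate]\label{corr}
One can attach a constant $\kappa(\Phi)$ to each factor $\Phi$, with
\[ \kappa(\prm)=1,\qquad\kappa(\lambda_F\lambda_G)=\int_0^\infty F'(t)G'(t)\,dt, \]
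so that the following holds. Let $\Phi_1,\dots,\Phi_k$ be fixed factors, at most one of them equal to $\prm$, whose levels sum to less than $1/2$. Then
\[ \E\prod_{i=1}^k\Phi_i(n+h_i)=L^{-k}\Big(\Sing(h)\prod_{i=1}^k\kappa(\Phi_i)+o\big(1+\Sing(h)\big)\Big), \]
uniformly for distinct integers $h_1,\dots,h_k\in[0,L]$.
\end{proposition}

\begin{lemma}[Gallagher's mean value, for boxes]\label{gallagher}
Let $I_1,\dots,I_k\subseteq[0,1]$ be fixed intervals. The sum of $\Sing(h)$ over all tuples of distinct integers $h_i\in LI_i$ is $(|I_1|\cdots|I_k|+o(1))L^k$.
\end{lemma}

We begin by designing the weight for a single cell. Let $f\in L^2((0,\infty)^K)$ have bounded support. For distinct $a,b\in\{1,\dots,K\}$ put
\[ M_a(f):=\int\Big(\int f\,dt_a\Big)^2,\qquad M_{ab}(f):=\int\Big(\iint f\,dt_a\,dt_b\Big)^2, \]
where the outer integrals are over the remaining variables. The next lemma is a form of Maynard's observation \cite{maynard} that a long tuple compensates for a small sieve level.

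\begin{lemma}\label{one-cell}
For every $\delta>0$ there are $K\geq3$ and a finite sum
\[ f(t_1,\dots,t_K)=\sum_l\prod_{a=1}^Kf_{l,a}(t_a), \]
with real $f_{l,a}\in C_c^\infty(0,\infty)$ and $\sum_as(f_{l,a})<\delta$ for each $l$, such that
\begin{equation}\label{variational}
\int f^2=1\qquad\text{and}\qquad\sum_aM_a(f)-11\sum_{a\neq b}M_{ab}(f)>\frac1{200}.
\end{equation}
The last sum is over ordered pairs.
\end{lemma}

\begin{proof}
Define $A,u,v>0$ by $A^2=\delta^2/(44K)$, $u=A^2(1-e^{-1/\delta})$ and $v=e^{1/\delta}u$. Take $K$ so large that $v<\delta/2$. The function $g(t):=At^{-1}\one_{[u,v]}(t)$ satisfies
\[ \int g^2=1,\qquad K\Big(\int g\Big)^2=\frac1{44},\qquad K\int tg(t)^2\,dt=\frac\delta{44}. \]
Let $T:=\{t\in(0,\infty)^K:\sum_at_a<\delta\}$ and $f_0(t):=\one_T(t)\prod_ag(t_a)$. Then $\int f_0^2\leq1$ and $M_{ab}(f_0)\leq(\int g)^4$.

To bound $M_a(f_0)$ from below, regard the $t_b$ with $b\neq a$ as independent random variables with density $g^2$. By Markov's inequality, their sum is less than $\delta/2$ with probability at least $1/2$. When this happens, $t\in T$ for every $t_a\in[u,v]$. Hence $M_a(f_0)\geq\frac12(\int g)^2$, and
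\[ \sum_aM_a(f_0)-11\sum_{a\neq b}M_{ab}(f_0)\geq\frac1{88}-\frac{11}{44^2}=\frac1{176}>\frac1{200}\int f_0^2. \]

All of these functionals are continuous on $L^2(T)$. The indicator functions of closed boxes contained in $T$ span a dense subspace of $L^2(T)$, and each is an $L^2$ limit of products of smooth functions supported in the same box. So the strict inequality between the two ends of the last display also holds for some $f$ of the required form. This $f$ is non-zero, and we normalise it.
\end{proof}

Now let $R$ be given. Take $K$ and $f$ from Lemma \ref{one-cell} with $\delta:=1/(10R)$, and let $Q$ be the product of the primes up to $RK$. Define test functions $F_{l,a}(t):=\int_t^\infty f_{l,a}$. Fix $r\leq R$ and put $k:=rK$. For a tuple $h=(h_{i,a})_{i\leq r,\,a\leq K}$ of $k$ distinct integers in $[0,L]$, our weight is
\[ \nu(n;h):=\prod_{i=1}^r\Big(\sum_l\prod_{a=1}^K\lambda_{F_{l,a}}(n+h_{i,a})\Big)^2. \]

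\begin{lemma}\label{moments}
The following estimates hold uniformly in $h$, with $\Sing:=\Sing(h)$, for all $i$ and all $a\neq b$:
\begin{align}
L^k\,\E\,\nu(n;h)&=\Sing+o(1+\Sing),\label{m0}\\
L^k\,\E\,\nu(n;h)\prm(n+h_{i,a})&=M_a(f)\Sing+o(1+\Sing),\label{m1}\\
L^k\,\E\,\nu(n;h)\prm(n+h_{i,a})\prm(n+h_{i,b})&\leq11M_{ab}(f)\Sing+o(1+\Sing).\label{m2}
\end{align}
Uniformly for integers $h_0\in[0,L]$ not among the entries of $h$, we have
\begin{equation}\label{stray}
L^{k+1}\,\E\,\nu(n;h)\prm(n+h_0)=\Sing(h,h_0)+o\big(1+\Sing(h,h_0)\big).
\end{equation}
Finally, if $h'$ is a second such tuple and $H$ is the set of all entries of $h$ and $h'$, then
\begin{equation}\label{fourth}
\E\,\nu(n;h)\nu(n;h')\ll L^{-|H|}\big(1+\Sing(H)\big).
\end{equation}
\end{lemma}

\begin{proof}
Expanding the squares writes $\nu(n;h)$ as a finite sum of products of $k$ factors of the form $\lambda_F\lambda_G$. In each product the total level is less than $2r\delta\leq1/5$. We apply Proposition \ref{corr} to each one. The sum of the resulting constants splits as a product over $i$, and each $i$ contributes
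\[ \sum_{l,l'}\prod_{a=1}^K\int f_{l,a}f_{l',a}=\int f^2=1. \]
This proves \eqref{m0}. Including the extra factor $\prm(n+h_0)$ proves \eqref{stray}.

In \eqref{m1} we may, by \eqref{at-primes}, replace each $\lambda_{F_{l,a}}(n+h_{i,a})$ for the given pair $(i,a)$ by the constant $F_{l,a}(0)=\int f_{l,a}$. The factor at $h_{i,a}$ is then $\prm$, and the contribution of the index $i$ becomes $M_a(f)$.

In \eqref{m2} we make this replacement at both $h_{i,a}$ and $h_{i,b}$. The modified weight is still a square, so we may then replace $\prm(n+h_{i,b})$ by any upper bound for it. Choose $\gamma\in C_c^\infty(0,\frac1{10})$ with $\int\gamma=1$ and $\int\gamma^2\leq11$, and put $G(t):=\int_t^\infty\gamma$. By \eqref{at-primes} we have $\prm(n+h_{i,b})\leq\lambda_G(n+h_{i,b})^2$. The total level is now less than $2/5$, and the index $i$ contributes $M_{ab}(f)\int\gamma^2$.

For \eqref{fourth}, expand both weights and collect the divisor sums attached to each element of $H$ into one factor. The total level is again less than $2/5$. Only finitely many lists of factors arise as $h$ and $h'$ vary, so Proposition \ref{corr} applies uniformly.
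\end{proof}

\begin{proof}[Proof of Proposition \ref{isolate}]
Let $B_1,\dots,B_r$ be the cells of $\Gamma$. Let $\mathcal H$ be the set of tuples $h$ of distinct integers with $h_{i,a}\in\ell B_i$ for all $i$ and $a$. For large $x$ all their entries lie in $[0,L]$. We claim that
\begin{equation}\label{mass}
\sum_{h\in\mathcal H}\Sing(h)\gg|\mathcal H|>0.
\end{equation}
In the continuous case, Lemma \ref{gallagher} shows that the sum is $(V+o(1))L^k$, where $V:=\prod_i|B_i|^K$, while $|\mathcal H|\ll L^k$. In the discrete case every $h\in\mathcal H$ lists the same $k\leq RK$ multiples of $Q$. We have $r_p(h)=1$ for $p\leq RK$ and $r_p(h)\leq k<p$ otherwise, so $\Sing(h)$ is a positive constant. This proves \eqref{mass}.

Choose a random pair $(n,h)$, with $n\in(x,2x]$ and $h\in\mathcal H$, with probability proportional to $\nu(n;h)$. Let $X_i$ be the number of primes among $n+h_{i,1},\dots,n+h_{i,K}$. We have
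\[ \one_{X_i=1}\geq X_i-X_i(X_i-1). \]
Sum \eqref{m0}, \eqref{m1} and \eqref{m2} over $h\in\mathcal H$, using \eqref{mass} to absorb the errors. With \eqref{variational}, this gives
\begin{equation}\label{exactly-one}
\Prob(X_i=1)\geq\frac1{200}-o(1).
\end{equation}

Call $(n,h)$ \emph{clean} if every prime in $n+\ell I(\Gamma)$ is one of the $n+h_{i,a}$. In the discrete case there are only $O(1)$ other integers in this interval, and by \eqref{stray} each is prime with probability $O(1/L)$. In the continuous case, sum \eqref{stray} over $h\in\mathcal H$ and $h_0\in[0,\eta L]$ and apply Lemma \ref{gallagher}. The expected number of other primes is at most $(\eta V+o(1))/(V+o(1))$. In both cases, therefore,
\begin{equation}\label{clean}
\Prob\big((n,h)\text{ is not clean}\big)\leq\eta+o(1).
\end{equation}

Let $\Prob_x$ be the law of $n$ conditioned on $(n,h)$ being clean. If $(n,h)$ is clean then $n$ has the profile $N_n(B_i)=X_i$, which gives (a). Since $\frac1{200}-\eta>\eta$, property (b) follows from \eqref{exactly-one} and \eqref{clean}.

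To prove (c), put $\Omega(n):=\sum_{h\in\mathcal H}\nu(n;h)$, so that $\E\,\Omega=V+o(1)$. A given set $H$ arises in \eqref{fourth} from $O(1)$ pairs $(h,h')$. Hence, by Lemma \ref{gallagher},
\[ \E\,\Omega^2\ll\sum_{j=k}^{2k}L^{-j}\sum_{\substack{H\subseteq[0,L]\cap\Z\\|H|=j}}\big(1+\Sing(H)\big)\ll1. \]
For large $x$ a pair is clean with probability at least $1/2$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{spread}
\Prob_x(E)\leq\frac{2\,\E\,\Omega\one_E}{\E\,\Omega}\leq\frac{2(\E\,\Omega^2)^{1/2}}{V+o(1)}\Big(\frac{|E|}x\Big)^{1/2},
\end{equation}
as required.
\end{proof}

\section{Correlation estimates for $\lambda_F$}\label{sec-corr}

We now prove Proposition \ref{corr}. Estimates of this kind originate with Goldston and Y{\i}ld{\i}r{\i}m \cite{gy}. We use the Fourier-analytic method of Green and Tao \cite[Appendix D]{green-tao} and of the Polymath project \cite{polymath}, and give the details because we need a prime factor, growing shifts and up to four divisor sums at one shift.

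\medskip
\noindent\textit{Reduction to an Euler product.}
List all the test functions that occur as $(F_j)_{j\in\mathcal J}$, and let $i(j)$ be the index of the factor containing $F_j$. If one of the factors is $\prm$, we take it to be $\Phi_1$ and speak of the \emph{prime case}. Call a residue $n$ modulo $q$ \emph{allowed} if we are not in the prime case, or if we are and $(n+h_1,q)=1$. Let $k'$ be the number of factors other than $\prm$. Until the end of the proof, products and sums over $i$ run over these $k'$ factors.

Expand each $\lambda_{F_j}$ as a sum over squarefree $e_j$, and let $q$ be the least common multiple of the $e_j$. In a non-zero term we have $q\leq x^\vartheta$, where $\vartheta<1/2$ is the total level. Each $q$ arises from at most $\tau(q)^{|\mathcal J|}$ tuples $\mathbf e=(e_j)$, where $\tau$ is the divisor function. The conditions
\begin{equation}\label{divisibility}
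e_j\mid n+h_{i(j)}\qquad(j\in\mathcal J)
\end{equation}
define at most one residue class modulo $q$. Let $\rho(\mathbf e)$ be the proportion of allowed residues that satisfy them.

Outside the prime case, the number of $n\in(x,2x]$ satisfying \eqref{divisibility} is $x\rho(\mathbf e)+O(1)$. In the prime case, the number of such $n$ with $n+h_1$ prime is
\[ \big(\pi(2x+h_1)-\pi(x+h_1)\big)\rho(\mathbf e)+O(\mathcal E(q)), \]
where
\[ \mathcal E(q):=\max_{y\leq3x}\max_{(a,q)=1}\Big|\pi(y;q,a)-\frac{\pi(y)}{\phi(q)}\Big|. \]
The Bombieri--Vinogradov theorem \cite[Chapter 28]{davenport} states that $\sum_{q\leq x^\vartheta}\mathcal E(q)\ll_AxL^{-A}$ for every $A$. By Cauchy--Schwarz and the trivial bound $\mathcal E(q)\ll x/\phi(q)$, the same holds with the weight $\tau(q)^{|\mathcal J|}$ inserted. Using the prime number theorem, we conclude in both cases that the average to be estimated equals
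\begin{equation}\label{reduced}
(1+o(1))L^{k'-k}\,\Sigma+O(L^{-k-1}),\qquad\Sigma:=\sum_{\mathbf e}\rho(\mathbf e)\prod_j\mu(e_j)F_j\Big(\frac{\log e_j}L\Big).
\end{equation}

By Fourier inversion, applied to a smooth compactly supported extension of $\exp(t)F_j(t)$, there are Schwartz functions $\varphi_j$ with
\begin{equation}\label{fourier}
F_j(t)=\int_\R\varphi_j(\xi)\exp\big(-(1+\mathrm i\xi)t\big)\,d\xi\qquad(t\geq0).
\end{equation}
Write $z_j:=1+\mathrm i\xi_j$ and $s_j:=z_j/L$. The Chinese remainder theorem gives
\begin{equation}\label{euler}
\Sigma=\int\prod_pE_p\prod_j\varphi_j(\xi_j)\,d\xi_j,
\end{equation}
where $E_p$ is the average, over allowed residues $n$ modulo $p$, of
\begin{equation}\label{local}
\prod_j\big(1-p^{-s_j}\one_{p\mid n+h_{i(j)}}\big).
\end{equation}
If all terms are replaced by their absolute values, the Euler product is at most $\prod_p(1+O(p^{-1-1/L}))\ll L^{O(1)}$. This justifies the interchange of sum and integral. It also allows us to restrict \eqref{euler} to the region where all $|\xi_j|\leq L^{1/2}$, at a cost of $O(L^{-k-1})$. The estimates below are uniform in this region and in $h$.

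\medskip
\noindent\textit{Separating the shifts.}
Put
\[ a_i(p):=\prod_{j:\,i(j)=i}(1-p^{-s_j}),\qquad Z_{i,p}:=1-\frac{1-a_i(p)}p,\qquad Z_i:=\prod_pZ_{i,p}. \]
If $p>L$ then $h_1,\dots,h_k$ are distinct modulo $p$. So $E_p=1-\sum_i(1-a_i(p))/p^*$, where $p^*\in\{p,p-1\}$ is the number of allowed residues. Therefore
\[ E_p=(1+O(p^{-2}))\prod_iZ_{i,p},\qquad\sigma_p(h)=1+O(p^{-2})\qquad(p>L). \]

If $p\leq L$ then $1-p^{-s_j}\ll L^{-1/2}\log p$. The product \eqref{local} equals $1$ when $p$ divides none of $n+h_1,\dots,n+h_k$, and it is $O(L^{-1/2}\log p)$ on the $O(1)$ other allowed residues. Hence
\[ E_p=\Big(1-\frac{r_p(h)}p\Big)\Big(1-\frac1p\Big)^{k'-k}+O\Big(\frac{\log p}{pL^{1/2}}\Big). \]
Similarly $Z_{i,p}=1-1/p+O(p^{-1}L^{-1/2}\log p)$, and so
\[ E_p=\Big(\sigma_p(h)+O\Big(\frac{\log p}{pL^{1/2}}\Big)\Big)\prod_iZ_{i,p}\qquad(p\leq L). \]
Now $0\leq\sigma_p(h)\leq(1-1/p)^{-k}$. Multiplying over all $p$ and using Mertens' estimates, we obtain
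\begin{equation}\label{separated}
\prod_pE_p=\Big(\Sing(h)+O\Big(\frac{(\log L)^{k+1}}{L^{1/2}}\Big)\Big)\prod_iZ_i.
\end{equation}

\medskip
\noindent\textit{A single shift.}
Fix $i$. Let $S$ range over the non-empty subsets of $\{j:i(j)=i\}$, and write $z_S:=\sum_{j\in S}z_j$ and $s_S:=z_S/L$. Then
\[ Z_{i,p}=1+\sum_S(-1)^{|S|}p^{-1-s_S}. \]
It follows that
\[ Y_p:=Z_{i,p}\prod_S(1-p^{-1-s_S})^{(-1)^{|S|}} \]
is $1+O(p^{-2})$, uniformly when all $\Re s_j\geq0$. Also $Y_p$ is continuous in the $s_j$, and it equals $1$ when they all vanish, because $\sum_S(-1)^{|S|}=-1$. In our region $s_j=O(L^{-1/2})$, so $\prod_pY_p=1+o(1)$. Since $\zeta(1+s)\sim1/s$ as $s\to0$, we get
\begin{equation}\label{single}
Z_i=(1+o(1))\prod_S\zeta(1+s_S)^{(-1)^{|S|}}=\frac{1+o(1)}L\prod_Sz_S^{(-1)^{|S|+1}}.
\end{equation}
As $|z_S|\geq1$, the last product grows at most polynomially in the $\xi_j$. We may therefore define
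\[ \kappa(\Phi_i):=\int\prod_Sz_S^{(-1)^{|S|+1}}\prod_{j:\,i(j)=i}\varphi_j(\xi_j)\,d\xi_j. \]
Insert \eqref{separated} and \eqref{single} into \eqref{euler}, and remove the restriction on the $\xi_j$ using the rapid decay of the $\varphi_j$. The result is
\[ \Sigma=L^{-k'}\Big(\Sing(h)\prod_i\kappa(\Phi_i)+o\big(1+\Sing(h)\big)\Big). \]
Together with \eqref{reduced}, this is the required estimate.

Finally, if $\Phi=\lambda_{F_1}\lambda_{F_2}$, then differentiating \eqref{fourier} shows that
\[ \kappa(\Phi)=\iint\frac{z_1z_2}{z_1+z_2}\,\varphi_1(\xi_1)\varphi_2(\xi_2)\,d\xi_1\,d\xi_2=\int_0^\infty F_1'(t)F_2'(t)\,dt. \]
This completes the proof of Proposition \ref{corr}.\qed

\section{Further remarks}

The lower density in Theorem \ref{proportion} is at least $\eps^A$, where $\eps$ is as in \eqref{shape} and $A$ is an absolute constant. Indeed the number of cells in $\eta\Gamma_J$ is absolute, and hence so are $K$, $f$ and the bound for $\limsup\E\,\Omega^2$. Every cell has length at least $\eta\eps^J$, so the quantity $V$ in \eqref{spread} is at least a fixed power of $\eps$. Our $A$ is enormous, and we do not prove that $d_{m+1}/d_m$ has a limiting distribution. The constants $C$ and $c$ in Theorems \ref{bounded} and \ref{square} are ineffective, since they come from suprema over all configurations.

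Theorem \ref{bounded} implies that the integers which occur infinitely often as a second difference $p_{m+2}-2p_{m+1}+p_m$ form a subset of $\Z$ with bounded gaps. Taking $D=D'$, it shows that for every $D$ there are infinitely many triples of consecutive primes within a bounded distance of an arithmetic progression of step $D$. It does not decide whether $d_{m+1}=d_m$ infinitely often.

One expects that any number of consecutive gaps can be given prescribed ratios. Our argument stops at two. To handle three gaps in the same way, one would need two specified cells to hold exactly one prime each at the same time. Lemma \ref{flank} can force the outer configurations to be occupied, but it gives no control on how many primes they contain.

\appendix
\section{Proof of Lemma \ref{gallagher}}

The case of equal intervals is due to Gallagher \cite{gallagher}, and we follow his approach. The case $k=1$ is trivial, so assume that $k\geq2$. Put $b_p(h):=\sigma_p(h)-1$ and, for squarefree $q$, put $b_q(h):=\prod_{p\mid q}b_p(h)$. Writing $\Delta:=\prod_{i<j}(h_i-h_j)$, we have
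\begin{equation}\label{bp}
|b_p(h)|\leq C_k\big(p^{-2}+p^{-1}\one_{p\mid\Delta}\big)
\end{equation}
for some constant $C_k$. Hence $\Sing(h)=\sum_qb_q(h)$, with absolute convergence, whenever the $h_i$ are distinct. Let $T_q(L)$ be $L^{-k}$ times the sum of $b_q(h)$ over the tuples in the lemma. We must show that $\sum_qT_q(L)\to|I_1|\cdots|I_k|$.

The quantity $1-r_p(h)/p$ is the proportion of residues modulo $p$ that avoid every $h_i$. Its mean over $h\in(\Z/p\Z)^k$ is therefore $(1-1/p)^k$, and so $b_p$ has mean zero. By the Chinese remainder theorem, $b_q$ is a $q$-periodic function of mean zero for every $q>1$. Only $O(L^{k-1})$ tuples have a repeated entry. Thus, for each fixed $q$,
\[ T_q(L)\to|I_1|\cdots|I_k|\,\one_{q=1}. \]

It remains to dominate $T_q(L)$ by a summable sequence. If a squarefree number $q_2$ divides $\Delta$, then some difference $h_i-h_j$ is divisible by a divisor $e\geq q_2^{1/k^2}$ of $q_2$. There are at most $2L/e$ non-zero multiples of $e$ in $[-L,L]$. So the number of our tuples with $q_2\mid\Delta$ is $O(\tau(q_2)q_2^{-1/k^2}L^k)$. If $\omega(q)$ denotes the number of prime factors of $q$, then \eqref{bp} gives
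\[ T_q(L)\ll C_k^{\omega(q)}\sum_{q_1q_2=q}\frac{\tau(q_2)}{q_1^2\,q_2^{1+1/k^2}}\ll q^{-1-1/(2k^2)}, \]
uniformly in $L\geq1$. The lemma follows by dominated convergence.\qed

\end{document}
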